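# Planar graph braid groups are homologically universal

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that every finite complex, after suspension, is a homotopy retract of the suspended ordered configuration space of a planar graph, and also of the suspended unordered one. Hence every finitely generated abelian group is a direct summand of a homology group of a pure planar graph braid group. This disproves the conjecture that ordered configuration spaces of graphs have torsion-free homology. We also disprove the An–Knudsen conjecture on generators for the homology of planar graph braid groups, and the conjecture that matching complexes of planar graphs are wedges of spheres. Finally, we construct planar graph braid groups whose torsion homology grows exponentially over all finite-index subgroups.

## 1. Introduction

All graphs are finite, and homology is integral unless stated otherwise. Let $\mathrm{Conf}_n(\Gamma)$ be the space of $n$-tuples of distinct points of a graph $\Gamma$, and let
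$$\pi:\mathrm{Conf}_n(\Gamma)\to\mathrm{UConf}_n(\Gamma)$$
be its quotient by the symmetric group $\mathfrak S_n$. A vertex is *essential* if it has degree at least 3. When $\Gamma$ is connected and has an essential vertex, these two spaces are classifying spaces for the pure graph braid group $P_n(\Gamma)$ and the graph braid group $B_n(\Gamma)$ [Ab, Sw].

### What was known

A central question is which homology these groups can have.

* **Ordered configurations.** Chettih and Lütgehetmann proved that $H_*(\mathrm{Conf}_n(\Gamma))$ is torsion-free when $\Gamma$ is a tree with loops. They conjectured this for every graph ([CL, Conjecture 1.3]; see also [HKW, Conjecture 1.7]). No torsion was known.
* **Unordered configurations.** Ko and Park [KP] showed that, for $n\ge2$, the group $H_1(B_n(\Gamma))$ has torsion exactly when $\Gamma$ is non-planar, and that this torsion has exponent 2. An [An] recently showed that every finite cyclic group is a summand of the homology of some $B_n(K_{a,b})$. His graphs are non-planar and, as he notes, his results are consistent with the conjecture for ordered configurations. To our knowledge, no torsion was known for any planar graph.
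* **Generators.** For planar $\Gamma$, An and Knudsen conjectured that $\bigoplus_n H_i(\mathrm{UConf}_n(\Gamma))$ is generated, under edge stabilization, by classes from disjoint unions of cycles, stars and theta graphs [AK, Conjecture 1.2]. This holds for $i=1$ [KP] and $i=2$ [AK].

### Results

Write $X\preceq Y$ if $X$ is a homotopy retract of $Y$, that is, if some composite $X\to Y\to X$ is homotopic to the identity. This relation is transitive and is preserved by suspension.

**Theorem A.** *For every nonempty finite simplicial complex $K$ there are integers $n_0,d\ge1$ and a connected, simple, bipartite planar graph $\Gamma$ of maximum degree at most 8 such that the following hold for every graph $\Lambda$ containing $\Gamma$ as a subgraph.*

1. *$\Sigma^{d+1}K\preceq\Sigma\,\mathrm{Conf}_{n_0}(\Lambda)$ and $\Sigma^{d+1}K\preceq\Sigma\,\mathrm{UConf}_{n_0}(\Lambda)$.*
2. *For all $n\ge n_0$ and $i\ge0$, the group $\widetilde H_i(K)$ is a direct summand of both $H_{i+d}(\mathrm{Conf}_n(\Lambda))$ and $H_{i+d}(\mathrm{UConf}_n(\Lambda))$.*

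Take $K$ to be a Moore space. Then any given finitely generated abelian group is a summand of the homology of $P_n(\Lambda)$ and of $B_n(\Lambda)$ for all large $n$. Here $\Lambda$ may be a suitable planar graph, any sufficiently large complete graph, or any complete bipartite graph with both parts sufficiently large. So the torsion-freeness conjecture is false. There is also a small non-planar counterexample:
$$\mathbb Z/3\ \text{ is a direct summand of }\ H_3(\mathrm{Conf}_5(K_{5,10})).$$

Part (1) also realizes cohomology operations, and these constrain generating sets. Call a homology class of a space $X$ *$r$-elementary* if it is the image of a homology class under some continuous map $\mathrm{UConf}_k(\Delta)\to X$ or $\mathrm{Conf}_k(\Delta)\to X$. Here $k$ is arbitrary, and $\Delta$ is a graph with at most $r$ essential vertices in each component.

**Theorem B.** *For every $r\ge1$ there are a connected planar graph $\Gamma$ and integers $n,i\ge1$ such that neither $H_i(\mathrm{Conf}_n(\Gamma))$ nor $H_i(\mathrm{UConf}_n(\Gamma))$ is generated by $r$-elementary classes.*

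Cycles, stars and theta graphs have at most two essential vertices, and edge stabilization is induced by continuous maps [AK, §2.2]. So the case $r=2$ disproves the An–Knudsen conjecture.

The torsion can also be made to persist in every finite cover.

**Theorem C.** *For every $m\ge2$ there are a connected planar graph $\Gamma$ and integers $n,i$ such that, for every subgroup $\Pi\le B_n(\Gamma)$ of finite index $k$, the group $H_i(\Pi)$ contains $(\mathbb Z/m)^k$.*

It follows that the mod $p$ homology growth of a planar graph braid group can exceed its $L^2$-Betti number (Section 5).

All three theorems rest on a combinatorial result. The *matching complex* $M(G)$ of a graph or hypergraph $G$ has as faces the sets of pairwise disjoint edges. Bayer, Jelić Milutinović and Vega [BJV] proved that $M(G)$ is contractible or homotopy equivalent to a wedge of spheres when $G$ is outerplanar. They conjectured the same for all planar graphs. This too is false.

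**Theorem D.** *For every nonempty finite simplicial complex $K$ there are an integer $a\ge0$ and a simple planar graph $G_0$ of maximum degree at most 4 such that $\Sigma^aK\preceq M(G_0)$.*

The integer $a$ cannot be bounded independently of $K$, because Ai and Shi [AS] proved that the torsion of $H_i(M(G))$ has bounded exponent for fixed $i$. The degrees in Theorems A–C likewise depend on the data. We make no claim about boundedness of torsion in a fixed degree.

### Method and credit

Jankiewicz and Schreve [JS] find products of free groups inside $B_n(\Gamma)$ by confining particles to disjoint subgraphs, and use them to study topological complexity and $L^2$-homology. We confine particles to subgraphs that touch. The resulting conflicts are recorded by a matching complex, and we show that this complex splits off the whole configuration space.

The folding step in that splitting follows Davis's argument for reflection groups [Da] and the stable splitting of polyhedral products [BBCG]. Section 3.1 reproves results of Skwarski and Barmak [Ba] on independence complexes. The passage from these to planar matching complexes, Lemma 3.3, is new. The cell count in Section 5 is modelled on the estimates of Avramidi, Okun and Schreve for graph products of large finite groups [AOS2, §5].

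## 2. Splitting off a matching complex

In this section $G$ is a nonempty simple bipartite graph without isolated vertices, with parts $C=\{c_1,\dots,c_n\}$ and $R$. Edges have length 1. Let $T_j$ be the union of the closed edges at $c_j$, and put $T_j^\circ=T_j\setminus R$. The sets $T_j^\circ$ are pairwise disjoint.

Give a point $x\in\prod_jT_j$ coordinates $s=(s_e)_{e\in E(G)}$ as follows. For an edge $e$ at $c_j$, let $s_e$ be the distance from $c_j$ to $x_j$ if $x_j\in e$, and let $s_e=0$ otherwise. This identifies $\prod_jT_j$ with the set of $s\in[0,1]^{E(G)}$ whose support contains at most one edge at each $c_j$. Put
$$
\begin{aligned}
U&=\textstyle\prod_jT_j^\circ=\{s\in\prod_jT_j:\max_e s_e<1\},\\
Q&=\{s:\text{the support of $s$ is a matching}\},\\
\partial Q&=Q\setminus U .
\end{aligned}
$$
Both $U$ and $Q$ consist of tuples of distinct points. The map $s\mapsto s/\sum_e s_e$ is a homeomorphism $\partial Q\to M(G)$, and $Q$ is the cone on $\partial Q$ with apex $0$. Hence
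$$Q/\partial Q\simeq\Sigma M(G).$$

**Lemma 2.1.** *Let $\Lambda$ be a graph containing $G$ as a subspace, with each $T_j^\circ$ open in $\Lambda$. There is a continuous map*
$$\kappa:\mathrm{UConf}_n(\Lambda)\to Q/\partial Q$$
*that sends $\pi(x)$ to $[x]$ for $x\in Q$, and sends the complement of $\pi(U)$ to the base point.*

*Proof.* Let $D=\mathrm{Conf}_n(\Lambda)\cap\prod_jT_j$, a closed subset of $\mathrm{Conf}_n(\Lambda)$. For $s\in D$ and an edge $e$, let $m_e$ be the maximum of $s_f$ over the edges $f\ne e$ of $G$ having the same endpoint in $R$ as $e$. Set $m_e=0$ if there are no such edges. Since no two particles coincide, $\min(s_e,m_e)<1$. So
$$\rho(s)_e=\frac{\max(s_e-m_e,\,0)}{1-\min(s_e,m_e)}$$
defines a continuous map $D\to[0,1]^{E(G)}$.

We have $\rho(s)_e>0$ only if $s_e>m_e$. Thus the support of $\rho(s)$ is contained in that of $s$ and has at most one edge at each vertex of $R$. Hence $\rho(s)\in Q$. If $s\in Q$ and $s_e>0$, then $m_e=0$, so $\rho$ is the identity on $Q$. If $s_e=1$, then $\rho(s)_e=1$, so $\rho(D\setminus U)\subset\partial Q$.

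The map $\pi$ is injective on $U$, and $\pi(U)$ is open. Define $\kappa(\pi(x))=[\rho(x)]$ for $x\in U$, and let $\kappa$ be the base point elsewhere. A configuration in $\pi(D\setminus U)$ has a particle in $R$, so it is not in $\pi(U)$. Therefore $\kappa\pi=[\rho]$ on all of $D$.

Since $\pi$ is a closed map, $\pi(D)$ is closed and $D\to\pi(D)$ is a quotient map. So $\kappa$ is continuous on $\pi(D)$. It is constant on the closed complement of $\pi(U)$. These two closed sets cover $\mathrm{UConf}_n(\Lambda)$, so $\kappa$ is continuous. ∎

For $q\ge2$, let $G^{(q)}$ be obtained from $G$ by replacing each $c_j$ by $q$ vertices $c_j^1,\dots,c_j^q$ with the same neighbours. It is a union of copies $T_j^1,\dots,T_j^q$ of the stars $T_j$, glued along $R$. We identify $T_j$ with $T_j^1$. Let $\phi:G^{(q)}\to G$ be the folding map, and put
$$Y_q=\{x\in (G^{(q)})^n:(\phi x_1,\dots,\phi x_n)\in Q\}\subset\mathrm{Conf}_n(G^{(q)}).$$

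This is a finite cube complex. It is the union of $q^n$ copies $Q^\alpha\subset\prod_jT_j^{\alpha_j}$ of $Q$, indexed by $\alpha\in\{1,\dots,q\}^n$. It is connected, since $Q^\alpha$ meets $Q^\beta$ whenever $\alpha$ and $\beta$ differ in one coordinate.

**Theorem 2.2.** *Let $\Lambda$ be a graph containing $G^{(2)}$ as a subspace, with each $T_j^\circ$ open in $\Lambda$.*

1. *$\Sigma^2M(G)$ is a homotopy retract of both $\Sigma\,\mathrm{Conf}_n(\Lambda)$ and $\Sigma\,\mathrm{UConf}_n(\Lambda)$.*
2. *Suppose that $\Lambda\setminus G^{(2)}$ contains an arc. Then for all $n'\ge n$ and $i\ge1$, the group $\widetilde H_{i-1}(M(G))$ is a direct summand of both $H_i(\mathrm{Conf}_{n'}(\Lambda))$ and $H_i(\mathrm{UConf}_{n'}(\Lambda))$.*

*Proof.* (1) Write $Y=Y_2$, with base point $(c_1^2,\dots,c_n^2)$. Let $A_j\subset Y$ be the subcomplex on which $x_j\in T_j^2$. The complement of $\bigcup_jA_j$ is $Q\setminus\partial Q$. A point $x\in A_j$ has no coordinate in $T_j^\circ$, so $\pi(x)\notin\pi(U)$. Hence the composite
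$$\gamma:\ Y\hookrightarrow\mathrm{Conf}_n(\Lambda)\xrightarrow{\ \pi\ }\mathrm{UConf}_n(\Lambda)\xrightarrow{\ \kappa\ }Q/\partial Q$$
is the quotient map collapsing $\bigcup_jA_j$. It suffices to show that $\Sigma\gamma$ has a homotopy section.

Put $X_0=Y$ and $X_j=Y/(A_1\cup\dots\cup A_j)$. Folding $T_j^1$ onto $T_j^2$ in the $j$th coordinate retracts $Y$ onto $A_j$ and maps every $A_l$ into itself. So it induces a retraction of $X_{j-1}$ onto the image $\bar A_j$ of $A_j$. Also $X_{j-1}/\bar A_j=X_j$.

Pinch the suspension coordinate, and apply the retraction on one half and the quotient map on the other. This gives a map
$$\Sigma X_{j-1}\to\Sigma\bar A_j\vee\Sigma X_j .$$
It is a homology isomorphism between simply connected CW complexes, hence a homotopy equivalence. Therefore $\Sigma X_{j-1}\to\Sigma X_j$ has a homotopy section. Composing these sections gives one for $\Sigma\gamma$.

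(2) Map $Y$ to $\mathrm{Conf}_{n'}(\Lambda)$ by appending $n'-n$ stationary particles outside $G^{(2)}$. The space
$$E=\mathrm{Conf}_{n'}(\Lambda)/(\mathfrak S_n\times\mathfrak S_{n'-n})$$
is a finite cover of $\mathrm{UConf}_{n'}(\Lambda)$. It maps to $\mathrm{UConf}_n(\Lambda)$ by forgetting the last $n'-n$ particles. Consider the composite
$$H_i(Y)\to H_i(\mathrm{Conf}_{n'}\Lambda)\to H_i(\mathrm{UConf}_{n'}\Lambda)\xrightarrow{\text{transfer}}H_i(E)\to H_i(\mathrm{UConf}_n\Lambda)\xrightarrow{\kappa_*}H_i(Q/\partial Q).$$

The cover $E$ pulls back to a trivial cover of $Y$, with one sheet for each $n$-element set of labels. So the composite is a sum over these sets, each term being induced by keeping the chosen particles and applying $\kappa$. If a stationary particle is kept, the resulting map is constant. The one remaining term is $\gamma_*$, which is split surjective by the proof of (1). Thus $H_i(Q/\partial Q)=\widetilde H_{i-1}(M(G))$ is a summand of every group in the sequence. ∎

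**Example 2.3.** For $G=K_{5,5}$ we have $n=5$ and $G^{(2)}=K_{5,10}$. The complex $M(K_{5,5})$ is the $5\times5$ chessboard complex, whose second homology is $\mathbb Z/3$ [SW]. By part (1), $\mathbb Z/3$ is a summand of $H_3(\mathrm{Conf}_5(K_{5,10}))$.

If $G$ is planar and every vertex of $C$ has degree 2, then $G^{(q)}$ is planar for every $q$, since it is obtained by adding parallel arcs. We next construct enough such graphs.

## 3. Matching complexes of planar graphs

### 3.1. Independence complexes

The *independence complex* $I(F)$ of a simple graph $F$ has as faces the independent sets of vertices. The next lemma is a form of Barmak's star cluster theorem [Ba].

**Lemma 3.1.** *Let $V_1,\dots,V_r$ be sets of vertices of $F$, with $r\ge1$. Form $F^+$ by adding vertices $z,y_1,\dots,y_r$ and joining each $y_j$ to $z$ and to all of $V_j$. Let $L\subset I(F)$ consist of the faces disjoint from at least one $V_j$. Then $I(F^+)\simeq\Sigma L$.*

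*Proof.* The complex $I(F^+)$ is the union of the cone $z*I(F)$ and the union $X$ of the closed stars of the $y_j$. These two subcomplexes intersect in $L$. The $y_j$ are pairwise non-adjacent in $F^+$, so the intersection of any nonempty family of their stars is a cone. By the nerve lemma, $X$ is contractible. A union of two contractible subcomplexes is homotopy equivalent to the suspension of their intersection. ∎

Each of the following two moves therefore suspends the independence complex, up to homotopy. In both, $L$ is the original independence complex.

* **Splitting.** Let $V$ be a set of neighbours of a vertex $x$. Delete the edges from $x$ to $V$, and apply Lemma 3.1 to the sets $\{x\}$ and $V$. When $|V|=1$, this subdivides an edge into four.
* **Uncrossing.** Let $ac$ and $bd$ be disjoint edges. Delete them, and apply Lemma 3.1 to $\{a,b\},\{b,c\},\{c,d\},\{d,a\}$. A set meets all four pairs exactly when it contains $\{a,c\}$ or $\{b,d\}$. The new piece is a $3\times3$ grid with corners $a,b,c,d$ in this cyclic order.

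**Lemma 3.2** (Skwarski, Barmak; see [Ba, §7]). *For every nonempty finite simplicial complex $K$ there is a simple planar graph $F$ of maximum degree at most 3 such that $I(F)$ is homotopy equivalent to an iterated suspension of $K$.*

*Proof.* The barycentric subdivision of $K$ is a flag complex, so it equals $I(F)$ for some $F$. Draw $F$ in the plane with finitely many transverse double crossings. Subdivide edges into four repeatedly, until the crossings lie in disjoint discs, each meeting the drawing in exactly two disjoint edges with endpoints on its boundary. Uncross in each disc. The graph is now planar.

If a vertex $x$ has degree at least 4, split it, taking for $V$ two neighbours that are consecutive around $x$. This preserves planarity and lowers the degree of $x$ by one. The other degrees are unchanged, and the new vertices have degrees 2, 2 and 3. Repeat until all degrees are at most 3. ∎

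### 3.2. Replacing a triple by a pentagon

Let $W$ be the graph with vertices $1,2,3,4,5,u,v,w$ and the following ten edges:
$$\text{pentagon edges } 12,\ 23,\ 34,\ 45,\ 51;\qquad\text{spokes } u5,\ u1,\ v2,\ w3,\ w4.$$
It embeds in a disc, meeting the boundary exactly in $u,v,w$.

**Lemma 3.3.** *Let $\mathcal G$ be a finite hypergraph with a three-element edge $t=\{u,v,w\}$. Form $\mathcal G'$ by deleting the edge $t$ and attaching a copy of $W$ at $u,v,w$. Then $\Sigma^2M(\mathcal G)\preceq M(\mathcal G')$.*

*Proof.* Let $N=M(W)$. Let $N'\subset N$ consist of the matchings with at most two spokes, and let $S\subset N'$ consist of those with none. The complex $S$ is a circle, with vertices $12,34,51,23,45$ in cyclic order.

*Claim 1. The inclusion $S\to N$ is null-homotopic.*

Push the loop $S$ across the triangle $\{34,v2,51\}$. It becomes the loop $(12,34,v2,51,23,45)$. The edge $\{v2,45\}$ of $N$ cuts this into the two loops
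$$(12,34,v2,45)\qquad\text{and}\qquad(v2,51,23,45).$$

The first lies in the join of the two points $12,v2$ with the path $(34,u5,w3,45)$. This join is a subcomplex of $N$, because the two points use only the vertices $v,1,2$ of $W$, and the path uses only the other five. Likewise, the second loop lies in the join of the two points $23,v2$ with the path $(51,w4,u1,45)$. Both joins are contractible, which proves the claim.

*Claim 2. The circle $S$ is a retract of $N'$.*

A simplicial complex deformation retracts onto the deletion of a vertex whose link is contractible. Starting from $N'$, delete $u1$, then $w3$, then $u5$. At the moment of deletion their links are the following trees.

| Vertex | Link |
|---|---|
| $u1$ | the path $(w4,23,45,v2,34)$ together with the edge $\{w3,45\}$ |
| $w3$ | the path $(u5,12,45,v2,51)$ |
| $u5$ | the path $(v2,34,12,w4,23)$ |

What remains is the union of $S$, the three triangles
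$$\{v2,w4,51\},\qquad\{v2,34,51\},\qquad\{w4,23,51\},$$
and the two edges $\{v2,45\}$ and $\{w4,12\}$. Fix $S$, send $v2$ and $w4$ to $51$, and extend linearly over the triangles. Send the two remaining edges to any paths in $S$ with the required endpoints. This is a retraction onto $S$, which proves the claim.

Let $D=t*S$ be the cone on $S$ with apex $t$. It is a disc. Claim 1 gives a map $f:D\to N$ that is the identity on $S$. Since $D$ is contractible, the retraction of Claim 2 extends to a map $g:N\to D$. Thus $g(N')\subset S$, and $g$ is the identity on $S$. The self-map $gf$ of the disc is the identity on its boundary, so it is homotopic to the identity relative to $S$.

Let $M_0\subset M(\mathcal G)$ consist of the matchings not using $t$. Let $L\subset M_0$ consist of those covering none of $u,v,w$. Then
$$\Sigma^2M(\mathcal G)\simeq M(\mathcal G)*S=(M_0*S)\cup(L*D).$$
A matching of $W$ that is not in $N'$ covers all of $u,v,w$. Therefore
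$$(M_0*S)\cup(L*N)\ \subset\ M(\mathcal G')\ \subset\ (M_0*N')\cup(L*N).$$
It follows that $\mathrm{id}_{M_0}*f$ and $\mathrm{id}_{M_0}*g$ restrict to maps
$$M(\mathcal G)*S\longrightarrow M(\mathcal G')\longrightarrow M(\mathcal G)*S .$$
Join the homotopy from $gf$ to the identity with $\mathrm{id}_{M_0}$. The result fixes $M_0*S$ and preserves $L*D$. So it is a homotopy from this composite to the identity. ∎

**Proof of Theorem D.** Take $F$ as in Lemma 3.2, embedded in the plane. For each vertex $x$ of $F$, thicken the union of the half-edges at $x$ to a closed disc $D_x$. Do this so that the midpoints of the edges at $x$ lie on $\partial D_x$, and so that the discs meet only in common midpoints. Let $t_x$ consist of these midpoints together with $3-\deg x$ further points of $\partial D_x$.

The triples $t_x$ are the edges of a hypergraph $\mathcal G$. Two of them meet exactly when the corresponding vertices of $F$ are adjacent, so $M(\mathcal G)=I(F)$. Replace the triples one at a time by copies of $W$, drawn in the discs $D_x$. The result is a simple planar graph $G_0$ without isolated vertices. Its degrees are at most 4, since each point lies in at most two triples and receives at most two spokes from each. By Lemma 3.3,
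$$\Sigma^{2|V(F)|}I(F)\preceq M(G_0).\qquad∎$$

**Corollary 3.4.** *For every nonempty finite simplicial complex $K$ there is a planar bipartite graph $G$ as in Section 2, with every vertex of $C$ of degree 2, such that $\Sigma^aK\preceq M(G)$ for some $a\ge0$.*

*Proof.* The matching complex of a simple graph is the independence complex of its line graph. Subdividing an edge $xy$ into four changes the line graph by a splitting move at the vertex $xy$, with $V$ the set of other edges at $y$. So it suspends the matching complex.

Let $G$ be obtained by subdividing every edge of $G_0$ into four. Let $R$ consist of the vertices and edge midpoints of $G_0$, and let $C$ consist of the remaining vertices. ∎

## 4. Proofs of Theorems A and B

**Proof of Theorem A.** Take $G$ and $a$ from the proof of Corollary 3.4, and put $n_0=|C|$ and $d=a+1$. Each $T_j$ is an arc joining a vertex of $G_0$ to an edge midpoint of $G_0$.

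Give the space $G^{(2)}$ the graph structure in which each $T_j^1$ is a single edge and each $T_j^2$ is a path of three edges. This graph is simple, bipartite and planar, with degrees at most 8. Connect its components in a chain by new edges attached at vertices of degree 2, and attach one pendant edge at another such vertex. The resulting graph $\Gamma$ is connected and retains these properties.

Suppose that $\Lambda$ contains $\Gamma$ as a subgraph. Each $T_j^\circ$ is the interior of an edge of $\Lambda$, so it is open. The pendant edge supplies an arc outside $G^{(2)}$. Since $\Sigma^aK\preceq M(G)$, both assertions follow from Theorem 2.2. ∎

**Proof of Theorem B.** Choose an odd prime $p$ with $2p-2>r$. Let $\mathcal P^1$ be the first Steenrod power on mod $p$ cohomology. It is natural, commutes with suspension, raises degree by $2p-2$, and is a derivation.

By Świątkowski's theorem [Sw, Theorem 0.1], each unordered configuration space of a connected graph with between 1 and $r$ essential vertices is homotopy equivalent to a complex of dimension at most $r$. For a point, an interval or a circle, the corresponding dimension is at most 1. The same bounds hold for the ordered spaces, which are covering spaces. So $\mathcal P^1$ vanishes on all these spaces.

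Suppose that every component of $\Delta$ has at most $r$ essential vertices. The configuration spaces of $\Delta$ are disjoint unions of products of the spaces just considered. By the Künneth formula and the derivation property, $\mathcal P^1$ vanishes on them too. By naturality, every $r$-elementary class $z$ of a space $X$ satisfies
$$\langle\mathcal P^1y,z\rangle=0\qquad\text{for all }y\in H^*(X;\mathbb F_p).\tag{$*$}$$
The classes satisfying $(*)$ form a subgroup.

Now apply Theorem A(1) to a triangulation of $\mathbb{CP}^p$, with $\Lambda=\Gamma$. Let $X$ be either configuration space of $n_0$ points. A generator $x\in H^2(\mathbb{CP}^p;\mathbb F_p)$ satisfies $\mathcal P^1x=x^p$, which is nonzero on the fundamental class. Use the maps
$$\Sigma^{d+1}\mathbb{CP}^p\to\Sigma X\to\Sigma^{d+1}\mathbb{CP}^p$$
to push the fundamental class forward and to pull $x$ back. After the suspension isomorphisms, we obtain $z\in H_{2p+d}(X;\mathbb Z)$ and $y\in H^{2+d}(X;\mathbb F_p)$ with $\langle\mathcal P^1y,z\rangle\ne0$. So $z$ violates $(*)$, and it does not lie in the subgroup generated by $r$-elementary classes. ∎

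## 5. Torsion in all finite covers

**Proof of Theorem C.** Apply Corollary 3.4 to a Moore space for $\mathbb Z/m$. This gives a graph $G$ and a degree $i\ge1$ such that $H_i(Q,\partial Q)$ contains $\mathbb Z/m$. Put $n=|C|$. Let $b$ be the number of cells of the cube complex $\partial Q$, and set $q=2b+1$. Let $\Gamma$ be a connected planar graph obtained from $G^{(q)}$ by adding bridges between vertices of $R$ in different components.

Let $\Pi\le B_n(\Gamma)$ have finite index $k$, and let $\theta:\widetilde B\to\mathrm{UConf}_n(\Gamma)$ be the corresponding cover. By asphericity, $H_i(\Pi)=H_i(\widetilde B)$.

*Step 1: lifting the collapse maps.* For each $\alpha\in\{1,\dots,q\}^n$, apply Lemma 2.1 to the copy $\bigcup_jT_j^{\alpha_j}$ of $G$. We get a map $\kappa_\alpha$ that sends the complement of a contractible open set $\pi(U^\alpha)$ to the base point. These $q^n$ open sets are pairwise disjoint, and each has $k$ disjoint lifts to $\widetilde B$.

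Map each lift to its own copy of $Q/\partial Q$ by $\kappa_\alpha\theta$, and map everything else to the base point. This defines
$$\widetilde\kappa:\widetilde B\to\bigvee_{kq^n}Q/\partial Q .$$
It is continuous, because $\kappa_\alpha\theta$ sends the frontier of each lift of $\pi(U^\alpha)$ to the base point.

Let $\widetilde Y\to Y_q$ be the pullback of $\theta$. Let $Z\subset Y_q$ be the subcomplex where some particle lies in $R$, and let $\widetilde Z\subset\widetilde Y$ be its preimage. Then $\widetilde Y\setminus\widetilde Z$ consists of $kq^n$ copies of $Q\setminus\partial Q$, one for each of the lifts above. The composite of $\widetilde Y\to\widetilde B$ with $\widetilde\kappa$ is the quotient map collapsing $\widetilde Z$. Consequently the natural map
$$\psi:H_i(\widetilde Y)\to H_i(\widetilde Y,\widetilde Z)\cong H_i(Q,\partial Q)^{kq^n}$$
factors through $H_i(\widetilde B)$. Its target contains a subgroup $A\cong(\mathbb Z/m)^{kq^n}$.

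*Step 2: counting cells.* On each cell of $\partial Q$, some particle is fixed at a vertex of $R$. So at most $q^{n-1}$ cells of $Z$ fold onto it, and $\widetilde Z$ has at most $\ell=kbq^{n-1}$ cells. By the exact sequence of the pair, both $J=\ker\psi$ and $\operatorname{coker}\psi$ are generated by at most $\ell$ elements.

*Step 3: lifting torsion.* Put $A_1=A\cap\operatorname{im}\psi$. The rule $\psi(y)\mapsto my$ is a well-defined homomorphism $A_1\to J/mJ$. Let $A_2$ be its kernel. Every element of $A_2$ has a preimage under $\psi$ that is killed by $m$.

The groups $A/A_1$ and $A_1/A_2$ embed in $\operatorname{coker}\psi$ and $J/mJ$ respectively. So $A/A_2$ is generated by at most $2\ell$ elements. Apply Smith normal form to the preimage of $A_2$ in $\mathbb Z^{kq^n}$. It shows that $A_2$ contains at least
$$kq^n-2\ell=kq^{n-1}\ge k$$
members of some $\mathbb Z/m$-basis of $A$.

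Lift $k$ of these to elements of $H_i(\widetilde Y)$ killed by $m$. This defines a homomorphism $(\mathbb Z/m)^k\to H_i(\widetilde Y)$ whose composite with $\psi$ is injective. Since $\psi$ factors through $H_i(\widetilde B)$, the group $(\mathbb Z/m)^k$ embeds in $H_i(\Pi)$. ∎

Graph braid groups embed in right-angled Artin groups [CW], so they are residually finite. Take $m=p$ prime in Theorem C, and let $\Pi_1\ge\Pi_2\ge\cdots$ be any chain of finite-index normal subgroups of $B_n(\Gamma)$ with trivial intersection. The universal coefficient theorem gives
$$b_i(\Pi_j;\mathbb F_p)\ \ge\ b_i(\Pi_j;\mathbb Q)+[B_n(\Gamma):\Pi_j].$$
By Lück's approximation theorem [Lü], the rational Betti numbers divided by the index converge to the $L^2$-Betti number. Hence
$$\liminf_{j\to\infty}\frac{b_i(\Pi_j;\mathbb F_p)}{[B_n(\Gamma):\Pi_j]}\ \ge\ b_i^{(2)}(B_n(\Gamma))+1 .$$
Thus the gap between mod $p$ and rational homology growth, discovered for right-angled Artin groups in [AOS1], occurs for planar graph braid groups at every prime.
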